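# Ellipticity and subellipticity in the holomorphic category

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kaliman and Zaidenberg proved that ellipticity, subellipticity and local ellipticity are equivalent for algebraic sprays. They left open whether ellipticity and subellipticity are equivalent for holomorphic sprays. We prove that they are equivalent on every smooth complex algebraic variety, where even the Oka property implies ellipticity. We also prove that the equivalence fails for Kähler manifolds in every dimension at least three. If $T$ is a two-dimensional complex torus, then the complement of a point in $T\times\mathbb C$ is always subelliptic, but it is elliptic only if $T$ is projective. Finally, we show that neither of subellipticity and local ellipticity implies the other.

## 1. Introduction

Manifolds are connected. Algebraic varieties are irreducible, separated and of finite type over $\mathbb C$. Sprays are holomorphic unless stated otherwise. A Zariski open subset of a complex manifold is the complement of a closed analytic subset.

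Let $U$ be an open subset of a complex manifold $X$. A *spray over $U$ with values in $X$* consists of a vector bundle $p\colon E\to U$ and a holomorphic map $s\colon E\to X$ with $s(0_x)=x$ for all $x\in U$. If $U=X$, it is a *spray on $X$*. Put
$$\mathcal D_x(s)=ds_{0_x}(E_x)\subset T_xX .$$
A family of sprays $s_i$ *dominates at $x$* if $\sum_i\mathcal D_x(s_i)=T_xX$. The manifold $X$ is

- *elliptic* if a single spray on $X$ dominates everywhere;
- *subelliptic* if a finite family of sprays on $X$ dominates everywhere;
- *weakly subelliptic* if, for each compact set, a finite family of sprays on $X$ dominates on that set;
- *locally elliptic* if each point $x$ has a Zariski open neighbourhood carrying a spray with values in $X$ that dominates at $x$.

Each of the first three properties implies that $X$ is *Oka* [G89], [F02], [F17, §5.6]. This means that holomorphic maps to $X$ from neighbourhoods of a compact convex set in any $\mathbb C^m$ can be approximated on that set by entire maps.

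### Previous results

Kaliman and Zaidenberg [KZ] proved that, for algebraic sprays on a smooth algebraic variety, ellipticity, subellipticity and local ellipticity are equivalent.

For holomorphic sprays, the Oka property is known to imply ellipticity for Stein manifolds (Gromov [G89]) and for projective manifolds (Forstnerič–Lárusson [FL]). Kusakabe and Matsumura [KM] extended both results to weakly pseudoconvex manifolds with a positive line bundle.

There are nonelliptic Oka manifolds [K20], [K26], including compact ones [KM]. To my knowledge, none of them has been shown to be subelliptic. The question whether every subelliptic manifold is elliptic ([F17, p. 230], [KZ, Introduction]) has remained open.

### New results

We first establish the holomorphic equivalence on the whole class of complex varieties considered in [KZ].

**Theorem A.** *Let $X$ be a smooth complex algebraic variety, not necessarily complete or quasi-projective. The following are equivalent:*

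1. *$X$ is elliptic;*
2. *$X$ is subelliptic;*
3. *$X$ is weakly subelliptic;*
4. *$X$ is covered by elliptic Zariski open subsets;*
5. *$X$ is Oka.*

*In this case there is a dominating holomorphic spray on a direct sum of algebraic line bundles over $X$.*

Theorem A contains the theorem of [FL], and it needs neither hypothesis of [KM]. Indeed, a punctured variety of dimension at least two is never weakly pseudoconvex, and a complete nonprojective variety has no positive line bundle.

The next theorem answers the general question negatively. It also shows that algebraicity cannot be dropped from Theorem A, even for Zariski open subsets of compact Kähler manifolds.

**Theorem B.** *Let $T$ be a compact complex torus of dimension two, and let*
$$X_T=(T\times\mathbb C)\setminus\{(0,0)\}.$$

1. *$X_T$ is subelliptic.*
2. *$X_T$ is elliptic if and only if $T$ is projective.*
3. *If $T$ has no nonconstant meromorphic functions, as is the case for a very general $T$, then $X_T$ is not locally elliptic.*

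*The same statements hold for $X_T\times\mathbb C^m$. Hence there are subelliptic, nonelliptic Kähler manifolds in every dimension at least three.*

**Theorem C.** *There is a complex manifold of dimension five which is weakly subelliptic and is covered by elliptic Zariski open subsets, but is not subelliptic.*

Theorems B and C determine all implications among the three conditions of [KZ] for general complex manifolds. Ellipticity implies the other two, and the remaining four implications are false.

Our counterexamples are noncompact. We do not decide whether subellipticity implies ellipticity for all compact manifolds or for all surfaces. Nor do we decide whether condition 4 of Theorem A can be weakened to local ellipticity.

The proof of Theorem A uses Gromov's twisting of a spray by a divisor [G89, 3.5.B] and the idea from [KZ] of composing sprays of rank one. Its use of a cone is related to [FL], and its control of a spray near a divisor is related to [K21]. The idea of obtaining meromorphic functions from the Taylor coefficients of a spray appears in [KM] and [K26]. For Theorems B and C we combine it with Rosenlicht's theorem.

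## 2. Proof of Theorem A

We use the following case of the Oka principle for stratified fibre bundles [F10, Theorem 1.4(B)].

**Oka principle.** *Let $Z\to S$ be a holomorphic submersion of a reduced complex space onto a reduced Stein space. Suppose that $S$ has a finite stratification by complex manifolds such that, over each stratum, $Z$ is a holomorphic fibre bundle with Oka fibre. If a continuous section is holomorphic on a closed subvariety $S_0\subset S$, then there is a holomorphic section over $S$ that agrees with it on $S_0$.*

We also use that the total space of a holomorphic vector bundle over an Oka manifold is Oka [F17, Theorem 5.6.5].

The composition argument in [KZ] rests on the homotopy invariance of the algebraic Picard group, which fails for the holomorphic Picard group. We replace it by constructing a spray of rank one together with a transport of a given vector bundle along it.

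**Proposition 2.1.** *Let $X$ be a smooth algebraic variety of dimension $n$ which is Oka, and let $E$ be an algebraic vector bundle of rank $r\geq0$ on $X$. Let $U\subset X$ be a nonempty affine open set over which $E$ is algebraically trivial. Let $u\colon U\to\mathbb C^n$ be an étale morphism, and let $v\in\mathbb C^n$. Then there exist*

- *an algebraic line bundle $p\colon L\to X$, algebraically trivial over $U$;*
- *a holomorphic spray $s\colon L\to X$ with $du(\mathcal D_x(s))=\mathbb Cv$ for all $x\in U$;*
- *a holomorphic homomorphism $\theta\colon p^*E\to s^*E$ that is the identity along the zero section of $L$.*

*Proof.* **Step 1: charts of controlled size.** Embed $U$ as a closed subvariety of $\mathbb C^m$, with coordinates $x=(x_1,\dots,x_m)$. The vector fields $\partial/\partial u_i$ on $U$ extend to polynomial vector fields on $\mathbb C^m$, of degree at most $a$, say. For a suitable constant $C>0$, put $R(x)=C(1+|x|)^a$. Then the field $\sum\zeta_i\,\partial/\partial u_i$ has norm at most $R(x)|\zeta|$ on the unit ball about $x$.

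Consequently its time-one flow $\psi_x(\zeta)\in U$, starting at $x\in U$, is defined and holomorphic in $(x,\zeta)$ on the set $R(x)|\zeta|<1$. It satisfies
$$u(\psi_x(\zeta))=u(x)+\zeta .$$
In particular, $\psi_x$ is injective.

**Step 2: a cone.** Define $\iota\colon U\times\mathbb C\to\mathbb C^{1+2m}$ by
$$\iota(x,t)=(t,\ tx_1,\dots,tx_m,\ tx_1^{a+1},\dots,tx_m^{a+1}).$$
Let $S$ be the closure of its image, an affine variety, and let $S_0=S\cap\{t=0\}$. The map $\iota$ identifies $U\times\mathbb C^*$ with $S\setminus S_0$, and it sends $U\times\{0\}$ to the origin $o\in S_0$.

On $S\setminus S_0$ put
$$\omega=|t|R(x)=C\,|t|^{1/(a+1)}\bigl(|t|(1+|x|)^{a+1}\bigr)^{a/(a+1)} .$$
The last factor is bounded on bounded subsets of $S\setminus S_0$. Hence $\omega$ extends continuously to $S$, with $\omega=0$ on $S_0$.

**Step 3: a stratified bundle.** Let $W$ be the total space of $\operatorname{Hom}(\mathbb C^r,E)\to X$. It is Oka. The trivialization of $E|_U$ gives $W|_U=U\times\operatorname{Mat}_r(\mathbb C)$. Put
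$$Z_1=\{(\sigma,\eta,B)\in S\times\mathbb C^n\times\operatorname{Mat}_r(\mathbb C):\ \omega(\sigma)|\eta|<1\},\qquad Z_2=(S\setminus S_0)\times W .$$
Over $S\setminus S_0$, where $\sigma=\iota(x,t)$, map $Z_1$ to $Z_2$ by
$$(\sigma,\eta,B)\longmapsto\bigl(\sigma,\ \psi_x(t\eta),\ I+tB\bigr).$$
This is an injective holomorphic map between manifolds of equal dimension, hence an open embedding. Glue $Z_1$ and $Z_2$ along it to obtain $Z\to S$.

The space $Z$ is Hausdorff. Points in different fibres are separated by the projection, and each fibre lies entirely in one of the Hausdorff open sets $Z_1$, $Z_2$. The projection is a holomorphic submersion. It is a trivial bundle with fibre $W$ over the manifold $S\setminus S_0$, and a trivial bundle with fibre $\mathbb C^{n+r^2}$ over $S_0$. Any stratification of $S_0$ therefore makes the Oka principle applicable.

The section
$$\sigma\longmapsto\Bigl(\sigma,\ \frac{v}{1+\omega(\sigma)|v|},\ 0\Bigr)\in Z_1$$
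is continuous on $S$ and holomorphic on $S_0$. Let $F\colon S\to Z$ be a holomorphic section agreeing with it on $S_0$. Near $S_0$ we have $F(\sigma)=(\sigma,\eta(\sigma),B(\sigma))\in Z_1$, with $\eta(o)=v$.

The $W$-component of $F\circ\iota$ gives, for $t\ne0$, a point $s(x,t)\in X$ and a linear map $\theta(x,t)\colon E_x=\mathbb C^r\to E_{s(x,t)}$. Whenever $\iota(x,t)$ is close to $o$, we have
$$s(x,t)=\psi_x(t\eta),\qquad \theta(x,t)=I+tB, \tag{1}$$
with $\eta$ and $B$ evaluated at $\iota(x,t)$. Thus $s$ and $\theta$ extend holomorphically to $U\times\mathbb C$, and
$$s(x,0)=x,\qquad\theta(x,0)=I,\qquad \partial_t\,u(s(x,t))\big|_{t=0}=v .$$

**Step 4: extension over $X\setminus U$.** Since $U$ is affine and $X$ is smooth and separated, $D=X\setminus U$ is a possibly empty divisor. We give it the reduced structure. Choose $b\ge1$ bounding the pole orders along $D$ of the functions $x_i$, the fields $\partial/\partial u_i$, the chosen frame of $E|_U$, and its dual frame. Fix an integer
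$$q>\max\{(a+1)b,\ 3b+1\}.$$
Let $L=\mathcal O_X(-qD)$, identified with $U\times\mathbb C$ over $U$.

Near a point $x_0\in D$, choose holomorphic coordinates, a holomorphic frame of $E$, and a local equation $h$ of $D$. There is a fibre coordinate $\tau$ on $L$ with $t=h^q\tau$. Let $(x,\tau)\to(x_0,\tau_0)$ with $x\notin D$, and put $\varepsilon=|h(x)|$. Since $q>(a+1)b$, we have $\iota(x,t)\to o$. So (1) applies, with $\eta$ and $B$ bounded.

For a small fixed $c>0$, we have $|h|\geq\varepsilon/2$ on the coordinate ball of radius $c\varepsilon$ about $x$. On this ball the field $\sum t\eta_i\,\partial/\partial u_i$ has size $O(\varepsilon^{q-b})=o(\varepsilon)$. Its trajectory from $x$ therefore stays in the ball up to time one. In the local coordinates, the point $x'=s(x,t)$ satisfies
$$|x'-x|=O(\varepsilon^{q-b}).$$

Let $g$ be the matrix expressing the frame of $E|_U$ in the local frame. On the same ball, $g^{\pm1}=O(\varepsilon^{-b})$ and $dg=O(\varepsilon^{-b-1})$. In the local frame, $\theta$ has the matrix
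$$g(x')(I+tB)g(x)^{-1}=I+O(\varepsilon^{q-3b-1}).$$

Hence $s$ and $\theta$ extend continuously to $L$ by setting $s=p$ and $\theta=\mathrm{id}$ over $D$. By Riemann's extension theorem, the extensions are holomorphic. ∎

*Proof of Theorem A.* The implications $1\Rightarrow2\Rightarrow3$ and $1\Rightarrow4$ are trivial, and $3\Rightarrow5$ was recalled above. A manifold covered by Zariski open Oka subsets is Oka [K21, Theorem 1.4], which gives $4\Rightarrow5$.

Assume that $X$ is Oka. Suppose that $s_E\colon E\to X$ is a spray on a direct sum of algebraic line bundles, dominating on an algebraic Zariski open set $\Omega$. Initially, take $E=0$ and $\Omega=\varnothing$.

If $\Omega\neq X$, choose an affine open set $U\not\subset\Omega$ that trivializes $E$ and admits an étale morphism $u$ to $\mathbb C^n$. Given $v\in\mathbb C^n$, take $L,s,\theta$ from Proposition 2.1 and define a spray on $L\oplus E$ by
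$$s'(l,e)=s_E(\theta_l\,e).$$
We have $s'(l,0)=s(l)$ and $s'(0,e)=s_E(e)$. Therefore
$$\mathcal D_x(s')=\mathcal D_x(s)+\mathcal D_x(s_E)\qquad(x\in X).$$

The bundle $L\oplus E$ is again trivial over $U$. Applying this step $n$ times, with $v$ running through a basis of $\mathbb C^n$, gives a spray dominating on $\Omega\cup U$. Since $X$ is Noetherian, finitely many such enlargements give a spray dominating everywhere. ∎

## 3. Sprays on manifolds with few meromorphic functions

Rosenlicht's theorem [R63] implies the following. If a linear algebraic group acts on an irreducible variety, then there is a nonempty invariant Zariski open subset on which finitely many invariant regular functions separate the orbits.

**Lemma 3.1.** *Let $H$ be a connected linear algebraic group, $V$ a finite-dimensional algebraic representation of $H$, and $P\to M$ a holomorphic principal $H$-bundle over a complex manifold. Let $J\colon P\to V$ be holomorphic and equivariant. Then there are a proper closed analytic subset $\Sigma\subset M$ and meromorphic functions $\varphi_1,\dots,\varphi_l$ on $M$, holomorphic off $\Sigma$, with the following property. If $x,x'\notin\Sigma$ and $\varphi_i(x)=\varphi_i(x')$ for all $i$, then the orbits $J(P_x)$ and $J(P_{x'})$ coincide.*

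*Proof.* The Zariski closure $Z$ of $J(P)$ is $H$-invariant. It is irreducible because $P$ is a connected manifold. Let $Z^\circ\subset Z$ and $\psi_1,\dots,\psi_l$ be the open set and the functions given by Rosenlicht's theorem.

The set $J^{-1}(Z\setminus Z^\circ)$ is an invariant proper analytic subset of $P$, so it is the preimage of a proper analytic subset $\Sigma\subset M$. For a local holomorphic section $\sigma$ of $P$, the map $J\circ\sigma$ takes values in $Z^\circ$ off $\Sigma$. Hence $\psi_i\circ J\circ\sigma$ is meromorphic, and holomorphic off $\Sigma$. By invariance it is independent of $\sigma$. These local functions define $\varphi_i$. ∎

Call a subset of a manifold *thin* if it is a countable union of proper closed analytic subsets. Say that two points are *inseparable* if every meromorphic function that is holomorphic at both takes the same value at them.

**Corollary 3.2.** *Let $E\to M$ be a holomorphic vector bundle, and let $f$ be a holomorphic map from a neighbourhood of the zero section to $\mathbb C^n$. There is a thin set $\Sigma\subset M$ with the following property. For any inseparable $x,x'\notin\Sigma$, there is a linear isomorphism $A\colon E_x\to E_{x'}$ such that $f\circ A=f|_{E_x}$ as germs at $0_x$.*

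*Proof.* For each $k$, apply Lemma 3.1 to the frame bundle of $E$, with $J$ the fibrewise Taylor polynomial of $f$ of degree $k$. Let $\Sigma$ be the union of the exceptional sets.

For inseparable $x,x'\notin\Sigma$, the isomorphisms $A$ for which the required identity holds to order $k$ form a nonempty Zariski closed subset of $\operatorname{Iso}(E_x,E_{x'})$. These sets decrease with $k$. By Noetherianity they stabilize, so they have a common element. ∎

## 4. Proof of Theorem B

Write $T=\mathbb C^2/\Lambda$, $G=T\times\mathbb C$ and $X=X_T=G\setminus\{0\}$. Brackets denote classes modulo $\Lambda$.

### 4.1. Subellipticity

We first use the Serre construction to find a vector bundle $N$ on $T$ with a homomorphism $\alpha\colon N\to\mathcal O_T$ that vanishes exactly at $0$.

Let $\mathcal I$ be the ideal sheaf of $0\in T$, and let $L\in\operatorname{Pic}^0(T)$ be nontrivial. By Serre duality, $H^2(T,L)=H^0(T,L^{-1})^*=0$. Since $\mathcal Hom(\mathcal I,L)=L$, the local-to-global spectral sequence gives an exact sequence
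$$\operatorname{Ext}^1(\mathcal I,L)\longrightarrow H^0\bigl(T,\mathcal Ext^1(\mathcal I,L)\bigr)\longrightarrow H^2(T,L)=0 .$$
The sheaf $\mathcal Ext^1(\mathcal I,L)$ is supported at $0$, where it is generated by the Koszul extension $0\to\mathcal O\to\mathcal O^2\to\mathcal I\to0$. So there is a global extension
$$0\to L\to N\xrightarrow{\ \alpha\ }\mathcal I\to0$$
that is isomorphic to the Koszul extension near $0$. The sheaf $N$ is locally free of rank two, and $\alpha$ is the required homomorphism.

Choose a basis $\xi_1,\xi_2$ of $\mathbb C^2$ with $\mathbb C\xi_1\cap\Lambda=\{0\}$, and put $\xi_0=0$. For $i=0,1,2$, define
$$\pi_i\colon G\to T,\qquad\pi_i(y,w)=y-[w\xi_i].$$
On the bundle $\pi_i^*N|_X$ put
$$s_i(y,w;e)=\bigl(y+[\alpha(e)\xi_i],\ w+\alpha(e)\bigr).$$
This map preserves $\pi_i$. If $\pi_i(y,w)\neq0$, its value is therefore not the origin. If $\pi_i(y,w)=0$, then $\alpha(e)=0$ and its value is $(y,w)\in X$. Thus $s_i$ is a spray on $X$, and
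$$\mathcal D_{(y,w)}(s_i)=\mathbb C\,(\xi_i,1)\quad\text{whenever }\pi_i(y,w)\neq0 .$$
On the trivial bundle $X\times\mathbb C^2$, define a fourth spray by
$$s_3(y,w;v)=(y+[wv],\ w).$$
It also takes values in $X$.

At a point $(y,0)\in X$, each $\pi_i$ equals $y\neq0$, and the three vectors $(\xi_i,1)$ span the tangent space. At a point with $w\neq0$, the spray $s_3$ supplies all directions along $T$. At such a point $\pi_0-\pi_1=[w\xi_1]\neq0$, so $s_0$ or $s_1$ supplies a transverse direction. The four sprays dominate everywhere, which proves assertion 1.

If $T$ is projective, then $X$ is algebraic, so it is elliptic by Theorem A.

### 4.2. Nonellipticity

We recall the algebraic reduction of a torus [BL, Chapter 2]. If $T$ is not projective, there is a subtorus $T_0\ne0$ under which every meromorphic function on $T$ is invariant. If all meromorphic functions on $T$ are constant, we take $T_0=T$; in that case $T$ contains no curves.

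Assume that $T$ is not projective, and fix $x_0=(y_0,0)$ with $y_0\in T_0\setminus\{0\}$. We treat two cases together:

- (a) $U=X$;
- (b) $T$ has no nonconstant meromorphic functions, and $U$ is any Zariski open neighbourhood of $x_0$ in $X$.

We show that no spray over $U$ with values in $X$ dominates at $x_0$. This proves assertion 3 and the remaining half of assertion 2.

First, two points $(y,w),(y',w)\in U$ with $w\neq0$ and $y-y'\in T_0$ are inseparable in $U$. Indeed, the slice $U\cap(T\times\{w\})$ is all of $T$ in case (a), and $T$ minus a finite set in case (b). A meromorphic function on $U$ that is holomorphic at the two points restricts to a meromorphic function on this slice. The restriction extends to $T$ by Levi's theorem, so it is $T_0$-invariant.

Suppose now that $(E,p,s)$ is a spray over $U$ with values in $X$ that dominates at $x_0$. Consider its displacement
$$\delta\colon E\to G,\qquad\delta(e)=s(e)-p(e).$$
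Near the zero section, $\delta$ lifts to a map into the Lie algebra $\mathbb C^3$ that vanishes on the zero section. Apply Corollary 3.2 to this lift, and add $G\setminus U$ and $T\times\{0\}$ to the exceptional set. By the identity theorem on the fibres of $E$, we obtain a meagre set $\Sigma\subset G$ such that
$$\delta(E_x)=\delta(E_{x-x_0})\qquad\text{whenever }x\notin\Sigma\text{ and }x-x_0\notin\Sigma. \tag{2}$$

Since $s$ dominates at $x_0$, the map $(p,s)\colon E\to U\times X$ is a submersion at $0_{x_0}$. Hence $x_0\in s(E_x)$ for all $x$ near $x_0$. By Baire's theorem, we can choose such an $x$ outside $\Sigma\cup(\Sigma+x_0)$.

Then $x_0-x\in\delta(E_x)$. By (2), there is $e\in E_{x-x_0}$ with $\delta(e)=x_0-x$. For this vector,
$$s(e)=(x-x_0)+(x_0-x)=0\notin X,$$
a contradiction.

Finally, ellipticity and subellipticity pass from $X$ to $X\times\mathbb C^m$ by adding translations of $\mathbb C^m$. Ellipticity and local ellipticity pass from $X\times\mathbb C^m$ to $X$ by restricting a spray to the part of its base in $X\times\{0\}$ and projecting its values to $X$. This completes the proof of Theorem B. ∎

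## 5. Proof of Theorem C

### 5.1. The manifold

Let $F$ be the smooth toric surface whose fan consists of the origin and the rays through $(1,j)$, $j\in\mathbb Z$. It is the union of the charts $F_j=\mathbb C\times\mathbb C^*$, with coordinates $(x,y_j)$, glued over $x\neq0$ by $y_j=yx^{-j}$. The torus $(\mathbb C^*)^2$ acts on $(x,y)$ by multiplication. The one-parameter subgroup $\rho_j(\lambda)=(\lambda,\lambda^j)$ acts on $F_j$ by $(x,y_j)\mapsto(\lambda x,y_j)$.

Choose a free subgroup $\Gamma\subset SL_2(\mathbb Z)$ of infinite rank and a homomorphism $\chi\colon\Gamma\to(\mathbb C^*)^2$ with dense image. Put
$$Y=(SL_2(\mathbb C)\times F)/\Gamma,\qquad\gamma\cdot(g,\zeta)=(g\gamma^{-1},\chi(\gamma)\zeta).$$
This is a holomorphic fibre bundle over $SL_2(\mathbb C)/\Gamma$ with fibre $F$, so $\dim Y=5$.

The group $\mathbf G=SL_2(\mathbb C)\times(\mathbb C^*)^2$ acts on $Y$. Its Lie algebra is $\mathfrak g=\mathfrak{sl}_2\oplus\mathbb C^2$. The orbits are an open set $M$, on which the action is locally free, and a locally finite family of disjoint smooth hypersurfaces $D_j$, given by $x=0$ in $F_j$. The sets $Y_j=M\cup D_j$ are Zariski open and cover $Y$.

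**Every meromorphic function on $M$ is constant.** We use the theorem that a meromorphic function on a connected complex semisimple group which is invariant under a Zariski dense subgroup is constant [A82], [HM83]. The group $[\Gamma,\Gamma]$ is nonabelian and free, hence Zariski dense in $SL_2(\mathbb C)$, and it lies in $\ker\chi$. So the lift to $SL_2(\mathbb C)\times(\mathbb C^*)^2$ of a meromorphic function on $M$ is independent of the first factor. It is then invariant under the dense subgroup $\chi(\Gamma)$, so it is constant.

### 5.2. Sprays dominating on $Y_j$

Let $L_j=\mathcal O_Y\bigl(D_j-\sum_{i\neq j}D_i\bigr)$, and let $\tau$ be its canonical fibre coordinate over $M$. In terms of local holomorphic fibre coordinates $e$, we have $\tau=e/x$ near $D_j$, and $\tau=xe$ near $D_i$ for $i\ne j$. For $m\in M$ and $\tau\neq-1$, put
$$s_j(m,\tau)=\rho_j(1+\tau)\,m .$$

Over $Y_j$ this map is given in the fibres by $(x,y_j;e)\mapsto(x+e,y_j)$. It therefore extends holomorphically to $L_j|_{Y_j}$, with values in $Y_j$. Near a point of $L_j$ over $D_i$, with $i\neq j$, we have $1+xe\neq0$, so the group action gives a holomorphic extension there too. Thus $s_j$ is a spray on $Y$.

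Consider the spray $(l,v)\mapsto\exp(v)s_j(l)$ on $L_j\oplus(Y\times\mathfrak g)$. It dominates on $Y_j$, since $s_j$ supplies a direction transverse to the orbit $D_j$. Over $Y_j$ it takes values in $Y_j$, so each $Y_j$ is elliptic. Every compact set is covered by finitely many $Y_j$, so $Y$ is weakly subelliptic.

### 5.3. No finite family dominates

Say that a spray $s$ on $Y$ *moves* $D_j$ if $\mathcal D_q(s)\not\subset T_qD_j$ for some $q\in D_j$. It suffices to prove that each spray moves only finitely many $D_j$.

Fix a spray $(E,p,s)$ of rank $r$. Near the zero section over $M$, write
$$s(e)=\exp(f(e))\,p(e),\qquad f(e)\in\mathfrak g,\quad f(0_m)=0 .$$
By Corollary 3.2, there are a thin set $\Sigma_0\subset M$ and a germ $f_*\colon(\mathbb C^r,0)\to\mathfrak g$ such that, for each $m\notin\Sigma_0$, the germ $f|_{E_m}$ equals $f_*$ in a suitable basis of $E_m$.

**Lemma 5.1.** *If $s$ moves $D_j$, then there is $e\in\mathbb C^r$ such that $f_*(te)=\log(1+t)\,(0;1,j)$ for $t$ near $0$.*

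*Proof.* **Step 1: jets along arcs.** Let $\mathfrak h$ be the Lie algebra of $SL_2(\mathbb C)\times\{1\}\times\mathbb C^*$. For $m\in M$, put
$$c_m(z,\eta)=\exp(\eta)\rho_j(z)\,m,\qquad z\in\mathbb C^*,\ \eta\in\mathfrak h .$$
This extends to $z=0$, holomorphically in all variables, and gives a chart of $Y$ at the point $c_m(0,0)\in D_j$. Moreover,
$$c_{\rho_j(\lambda)m}(z,\eta)=c_m(\lambda z,\eta). \tag{3}$$

Choose a frame of $E$ along the arc $z\mapsto c_m(z,0)$, near $z=0$. In this frame, the spray takes the form
$$(z,e)\longmapsto c_m\bigl(z+\Phi^0(z,e),\ \Phi^1(z,e)\bigr)$$
near $(z,e)=(0,0)$. Here $\Phi=(\Phi^0,\Phi^1)$ has values in $\mathbb C\oplus\mathfrak h$, and $\Phi(z,0)=0$.

Fix $k\geq1$, and consider $\Phi$ modulo $(z,e)^{k+1}$. Changes of frame act through the connected linear algebraic group $H_k=GL_r(\mathbb C[z]/(z^{k+1}))$. As $m$ varies, the frames modulo $z^{k+1}$ form a principal $H_k$-bundle over $M$. By Lemma 3.1, the $H_k$-orbit of the jet of $\Phi$ is a fixed orbit $O_k$ for all $m$ outside a proper analytic set $\Sigma_k$.

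By (3), replacing $m$ with $\rho_j(\lambda)m$ replaces $\Phi$ with
$$\bigl(\lambda^{-1}\Phi^0(\lambda z,e),\ \Phi^1(\lambda z,e)\bigr).$$
This defines an action of $\mathbb C^*$ on jets that normalizes the action of $H_k$. For each $\lambda$ there is an $m$ with both $m$ and $\rho_j(\lambda)m$ outside $\Sigma_k$. Hence $\mathbb C^*$ preserves $O_k$.

Since $s$ moves $D_j$, the linear form $\ell=\partial_e\Phi^0(0,0)$ is nonzero for $m$ in a nonempty open set. Fix such an $m$ outside $\bigcup_{k\geq0}\Sigma_k$, and fix a holomorphic frame along its arc.

**Step 2: approximate solutions.** We claim that for every $k\ge1$ there is $e_k(z)\in\mathbb C[z]^r$ with
$$\Phi(z,te_k(z))\equiv(t,0)\pmod{(z,t)^{k+1}}. \tag{4}$$

By Step 1, the stabilizer of the $k$-jet of $\Phi$ in $H_k\rtimes\mathbb C^*$ maps onto $\mathbb C^*$. So does a maximal torus of this stabilizer. The stabilizer therefore contains an algebraic one-parameter subgroup
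$$(z,e)\longmapsto(\mu^dz,A_\mu(z)e),\qquad\mu\in\mathbb C^*,\quad d\geq1 .$$
To order $k$, this means that
$$\Phi(\mu^dz,A_\mu(z)e)=\bigl(\mu^d\Phi^0(z,e),\ \Phi^1(z,e)\bigr).$$
In particular, $\ell\circ A_\mu(0)=\mu^d\ell$.

The one-parameter subgroup acts linearly on $(\mathbb C[z]/(z^{k+1}))^r$ by the rule $(\mu\cdot e)(\mu^dz)=A_\mu(z)e(z)$. Choose a weight vector $e_k$ with $\ell(e_k(0))=1$. Its weight must be $d$, so $A_\mu(z)e_k(z)=\mu^de_k(\mu^dz)$.

It follows that the $k$-jet of $\Psi(z,t)=\Phi(z,te_k(z))$ satisfies
$$\Psi(\mu^dz,\mu^dt)=\bigl(\mu^d\Psi^0(z,t),\ \Psi^1(z,t)\bigr).$$
Thus, to order $k$, $\Psi^0$ is linear and $\Psi^1$ is constant. Since $\Psi(z,0)=0$ and $\ell(e_k(0))=1$, this proves (4).

**Step 3: exact solutions.** Expand
$$\Phi(z,te)-(t,0)=\sum_{\nu\geq1}P_\nu(z,e)\,t^\nu .$$
The $P_\nu$ are vector-valued polynomials in $e$ whose coefficients are holomorphic on a fixed disc $\Delta$ about $0$.

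Fix $N$. The coefficients of $P_1,\dots,P_N$ define a holomorphic map $\kappa$ from $\Delta$ to an affine space. Let $B$ be the Zariski closure of $\kappa(\Delta)$; it is irreducible. Suppose that the system $P_1=\dots=P_N=0$ has no solution over the algebraic closure of $\mathbb C(B)$. The Nullstellensatz then gives an identity
$$\beta=\sum_{\nu\leq N}Q_\nu\cdot P_\nu ,$$
where $0\neq\beta\in\mathbb C[B]$ and the entries of $Q_\nu$ lie in $\mathbb C[B][e]$. Substituting $\kappa(z)$ and $e_k(z)$ and using (4), we get $\beta(\kappa(z))=O(z^{k+1-N})$ for every $k\geq N$. Hence $\beta\circ\kappa=0$, contrary to the definition of $B$.

The system is therefore solvable over a nonempty Zariski open subset of $B$, and so for all $z$ outside a discrete subset of $\Delta$. This holds for every $N$. By Hilbert's basis theorem, for all but countably many $z\in\Delta$, all the polynomials $P_\nu(z,\cdot)$ have a common zero $e$.

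Since $m\notin\Sigma_0$, only countably many $z\in\mathbb C^*$ satisfy $\rho_j(z)m\in\Sigma_0$. Choose $z\in\Delta\setminus\{0\}$ outside both countable sets, and put $m'=\rho_j(z)m$. Regarding the common zero $e$ as a vector in $E_{m'}$, we obtain, for small $t$,
$$s(t\,ze)=c_m(z+tz,0)=\rho_j(1+t)\,m' .$$
As $m'\notin\Sigma_0$, the lemma follows. ∎

Now consider the set of pairs $(e,c)\in\mathbb C^r\times\mathbb C$ such that
$$f_*(te)=\log(1+t)\,(0;1,c)$$
as germs in $t$. Comparing Taylor coefficients shows that this set is algebraic. Its projection to $\mathbb C$ is constructible, hence finite or cofinite.

Suppose that $s$ moves infinitely many $D_j$. By Lemma 5.1 the projection is cofinite, so it contains some $c\notin\mathbb Z$. Take a corresponding vector $e\in E_m$ with $m\notin\Sigma_0$, and lift the entire curve $t\mapsto s(te)$ to the covering $SL_2(\mathbb C)\times F$ of $Y$. The meromorphic function $y$ on $F$ pulls back to a meromorphic function on $\mathbb C$. Near $0$, this function is a nonzero multiple of $(1+t)^c$. Its logarithmic derivative is then $c/(1+t)$, which has a nonintegral residue. This is impossible.

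Every spray thus moves only finitely many $D_j$, and $Y$ is not subelliptic. This proves Theorem C. ∎
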